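\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}
\def\e{\varepsilon}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\EE{{\mathbb E}}
\def\d{\partial}
\def\g{\gamma}
\def\cP{{\mathcal P}}
\def\cI{{\mathcal I}}
\def\cG{{\mathcal G}}
\def\cU{{\mathcal U}}
\def\cV{{\mathcal V}}
\def\bL{{\mathbf L}}
\def\bB{{\mathbf B}}
\def\bR{{\mathbf R}}
\def\bN{{\mathbf N}}
\def\bT{{\mathbf T}}
\def\bD{{\mathbf D}}
\def\bZ{{\mathbf Z}}
\def\bP{{\mathbf P}}
\def\bQ{{\mathbf Q}}
\def\bLa{{\boldsymbol\Lambda}}
\def\Id{{\rm Id}}
\def\uu{\underline u}
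\def\supp{\operatorname{supp}}
\def\diag{\operatorname{diag}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{On hyperbolicity and smooth solvability:\\ generic quasi-linear systems in large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a generic first-order quasi-linear system of size $N\ge2$, in space dimension $d\ge N^3+N^2+5$, has a local $C^\infty$ solution for every $C^\infty$ Cauchy datum through a given point, although it is not hyperbolic. Our assumption is the linear independence of an explicit family of vectors built from the $1$-jet of the coefficients. It may degenerate to finite order at the initial time, so that transitions from hyperbolicity to ellipticity are allowed. Where it holds, the smooth solutions issued from one datum exist globally, and are uniformly dense among all continuous maps with that trace. Smooth maps are approximated in $C^\alpha$ for $\alpha<1/2$, which is false for $\alpha>1/2$. A local existence and non-uniqueness theorem holds for $d\ge N^2+N+5$, and applies to generic autonomous systems of size $N\ge3$. The proof is a Nash iteration which converges in $C^\infty$. Its building blocks are highly oscillating solutions whose profiles are theta functions on a Heisenberg nilmanifold.
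\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This paper is about the existence of solutions to the Cauchy problem
\begin{equation}\label{Cauchy}
\d_tu=\sum_{j=1}^dA_j(t,x,u)\d_{x_j}u+f(t,x,u),\qquad u(0,x)=h(x).
\end{equation}
Here $t\ge0$, $x\in\R^d$ and $u\in\R^N$ with $N\ge2$. The coefficients are real and smooth, that is $C^\infty$, on $\R^{1+d}\times\R^N$. The system is hyperbolic at a point if the principal symbol $\sum_j\xi_jA_j$ has real spectrum there for all $\xi\in\R^d$.

Since Hadamard, a defect of hyperbolicity has been expected to have two effects: solutions are unstable, and most smooth data have no solution. The first effect is established for large classes of systems. We show that the second one fails for generic quasi-linear systems in large dimension. For them the existence part of the Cauchy-Kovalevskaya theorem holds in $C^\infty$. What is lost is uniqueness, to the point that the datum says nothing about the solution at any positive time. The same happens for systems which undergo the transitions from hyperbolicity to ellipticity studied by Morisse \cite{Mo2}.

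The results are Theorems \ref{th.global} and \ref{th.local}, in Section \ref{sec.results}. They are proved in Sections \ref{sec.model} to \ref{sec.existence}.

\subsection{Background}

\subsubsection{The Lax-Mizohata theorem and scalar equations}

For linear systems, hyperbolicity is necessary for $C^\infty$ well-posedness by the theorems of Lax \cite{Lax} and Mizohata \cite{Miz}. In the linear case the closed graph theorem turns instability into non-existence. There is no such argument for nonlinear equations. Non-existence is nevertheless known for non-hyperbolic complex scalar equations with holomorphic nonlinearity, by work of Hounie and dos Santos Filho \cite{HS} and M\'etivier \cite{Me05}. Lerner, Morimoto and Xu \cite{LMX} extended it to scalar equations which are hyperbolic at $t=0$ only.

\subsubsection{M\'etivier's results for systems}

For analytic systems which are initially non-hyperbolic, M\'etivier \cite{Me05} proves that the flow is not H\"older continuous in Sobolev spaces. He also proves that most data in $H^{s'}$ have no $H^s$ solution if $s'<2s-1-d/2$; see also Ndoumajoud and Texier \cite{NT}. The upper bound on $s'$ is removed there only under additional spectral assumptions, so the case of $C^\infty$ data for general systems is left open. We settle it, in favor of existence, for generic systems in large dimension. That uniqueness can fail for some analytic nonlinear systems was discovered by M\'etivier in \cite{Me93}. Here it fails generically, and for every datum.

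\subsubsection{Transitions to ellipticity}

Lerner, Nguyen and Texier \cite{LNT} prove Hadamard instability in Sobolev spaces for systems whose eigenvalues leave the real axis at $t=0$. For one such transition, non-existence in a bounded range of Sobolev indices is proved in \cite{NT}. Morisse proves instability in Gevrey spaces, in the elliptic case \cite{Mo1} and for two transitions \cite{Mo2} modelled on the symbols
\begin{equation}\label{normal}
\begin{pmatrix}0&t\\-t&0\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}0&1\\-t&0\end{pmatrix}.
\end{equation}
His assumptions on the symbol bear on a single frequency. It follows from Proposition \ref{prop.extension} and Theorem \ref{th.global} that they do not imply non-existence for any smooth datum.

\subsubsection{Nash's iteration}

Cancelling an error by the quadratic mean of a fast oscillation is Nash's idea \cite{Na54}. It was developed by Gromov \cite{Gr} and brought to fluid equations by De Lellis and Sz\'ekelyhidi \cite{DS}. Improving one step by repeatedly adjusting the amplitudes goes back to K\"all\'en \cite{Ka}. These schemes give solutions of limited regularity. Ours converges in $C^\infty$ because the oscillations solve the linearized equation to all orders. In this they resemble the localized approximate solutions in H\"ormander's non-solvability theorem \cite{Ho}. The word \emph{free} below is chosen by analogy with free maps \cite{Gr}.

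\subsection{Overview of the paper}

A generic real system in many variables has characteristics at which the symbol has a two-dimensional kernel. Near some of them, the linearized operator is approximated by a $2\times2$ matrix $\Lambda'$ of vector fields on the five-dimensional Heisenberg group. On a compact quotient of this group, $\Lambda'$ is onto the functions of mean zero, and yet has a kernel (Section \ref{sec.model}).

The kernel provides waves which can be placed anywhere in space-time, with any slowly varying amplitude: there is no transport equation. These waves are circularly polarized, so the quasi-linear terms give them a non-zero mean, with which we cancel the mean part of an error. Surjectivity removes the oscillating part. In Section \ref{sec.osc} we obtain in this way compactly supported corrections of arbitrary accuracy. In Section \ref{sec.existence} we iterate them. The small divisor analysis of $\Lambda'$ is in the Appendix.

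\section{Main assumptions and results}\label{sec.results}

\subsection{Free systems}

Put $y=(t,x)\in\R^n$, with $n=1+d$. We view the entries of the first-order operator as vector fields on $\R^n$ which depend on the parameter $u$:
$$
X_{ij}(y,u)=\delta_{ij}\d_t-\sum_{k=1}^d(A_k)_{ij}(y,u)\,\d_{x_k}.
$$
The system is $\cP(u)=0$, where $\cP(u)_i=\sum_jX_{ij}(y,u)u_j-f_i(y,u)$. Let $\cI=\{11,12,21,22\}$, in this order. Consider the $N^3+N^2+6$ vectors
\begin{equation}\label{family}
X_{ij},\quad\d_{u_l}X_{ij}\quad(1\le i,j,l\le N),\qquad[X_I,X_{I'}]\quad(I<I'\text{ in }\cI),
\end{equation}
the brackets being taken at fixed $u$. Let $\cG(y,u)\ge0$ be the norm of their exterior product.

\begin{defi}[Free system]
Let $\cU$ be a relatively open subset of $\{t\ge0\}\times\R^N$. The system is \emph{free} on $\cU$ if on each compact subset of $\cU$ there holds $\cG\ge c\,t^m$, for some $c>0$ and $m\ge0$.
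\end{defi}

For the local result a weaker condition is enough. Given a function $u(y)$, write $X^u_{ij}(y)=X_{ij}(y,u(y))$. Then
\begin{equation}\label{total}
[X^u_I,X^u_{I'}]=[X_I,X_{I'}]+\sum_l\big((X^u_Iu_l)\,\d_{u_l}X_{I'}-(X^u_{I'}u_l)\,\d_{u_l}X_I\big).
\end{equation}

\begin{defi}[Weakly free system]
The system is \emph{weakly free} at the $1$-jet of $u$ at $y$ if the $N^2+N+6$ vectors
\begin{equation}\label{weak}
X^u_{ij},\qquad Y_i:=\d_{u_2}X_{i1}-\d_{u_1}X_{i2},\qquad[X^u_I,X^u_{I'}]\quad(I<I'\text{ in }\cI)
\end{equation}
are linearly independent at $y$.
\end{defi}

At $y=(0,x_0)$, the $1$-jet of a solution is determined by that of $h$ through the equation. We call it the \emph{initial jet}.

If the $X_{ij}$ are independent at a point, then $\xi_0\Id-\sum_j\xi_jA_j$ ranges over all real matrices. Hence a free system is hyperbolic at no point of $\cU$ with $t>0$, and a weakly free system is not hyperbolic.

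\begin{prop}[Genericity]\label{prop.generic}
\begin{enumerate}
\item If $d\ge N^3+N^2+5$, then $\cG^2$ is a non-zero polynomial in the $1$-jet of the $A_j$.
\item If $d\ge N^2+N+5$, the Gram determinant of \eqref{weak} at the initial jet is a non-zero polynomial in the $1$-jet of the $A_j$, the value of $f$, and $\d_xh(x_0)$. If $N\ge3$, it remains non-zero on autonomous systems $A_j=A_j(u)$.
\end{enumerate}
\end{prop}

\begin{proof}
We need one jet at which the vectors are independent. At the base point take $X_{11}=\d_t$, and give the other $X_{ij}$ independent spatial parts. The vectors $b^l_{ij}=\d_{u_l}X_{ij}$, and the derivatives of $X_{I'}$ in the directions $X_I$, can then be chosen freely among spatial vectors. So can the six brackets. This proves the first point and, with $f=0$ and $\d_xh=0$, the first half of the second.

In the autonomous case take $f=0$ and a jet with $X_{12}u_1=X_{21}u_2=X_{11}u_3=1$, all other $X_{ij}u_l$ being zero. It satisfies the equation. By \eqref{total} the brackets are
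$$
b^3_{12}-b^1_{11},\quad b^3_{21}-b^2_{11},\quad b^3_{22},\quad b^1_{21}-b^2_{12},\quad b^1_{22},\quad b^2_{22}.
$$
Together with $Y_i=b^2_{i1}-b^1_{i2}$ these are independent linear forms in $b$, so they take arbitrary spatial values.
\end{proof}

\subsection{The case of a transition}

The factor $t^m$ allows a free system to be hyperbolic at $t=0$. For instance, suppose that the $A_j$ are analytic and that $\cG\not\equiv0$. Then $\cG^2=t^kG$ with $G|_{t=0}\not\equiv0$. So the system is free near every point of $\{t=0\}$ outside a proper analytic subset, whatever its spectrum at $t=0$. Moreover every transition occurs in a free system.

\begin{prop}\label{prop.extension}
To any system \eqref{Cauchy} one can add new space variables $x'$, and terms $t\sum_jA'_j(x',u)\d_{x'_j}u$ with affine $A'_j$, so that the new system is free everywhere.
\end{prop}

\begin{proof}
Take new variables $x'_{ij}$, $x'_{ijl}$ and $x'_{II'}$, indexed like \eqref{family}. Replace $X_{ij}$ by $X_{ij}+tU_{ij}$, where
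$$
U_{ij}=\d_{x'_{ij}}+\sum_lu_l\,\d_{x'_{ijl}}+\sum_{I<ij}x'_I\,\d_{x'_{I,ij}},
$$
the last sum being present only if $ij\in\cI$. The components of \eqref{family} along the new variables are $tU_{ij}$, $t\d_{x'_{ijl}}$, and $t^2\d_{x'_{II'}}$ plus a combination of $U_I$ and $U_{I'}$. Hence $\cG\ge t^{N^3+N^2+12}$.
\end{proof}

The added terms do not change the principal symbol at $t=0$, nor at frequencies dual to the old variables. Starting from \eqref{normal}, we get free polynomial systems which are hyperbolic at $t=0$ and satisfy the assumptions of the instability theorems of \cite{Mo2}.

\subsection{Statement of the results}

\begin{theo}[Global existence and density]\label{th.global}
Assume that the system is free on $\cU$. Let $\Omega$ be a relatively open subset of $\{t\ge0\}$. Let $u_\star:\Omega\to\R^N$ be a continuous map with graph in $\cU$, whose trace $h=u_\star|_{t=0}$ is smooth. Then for every continuous $\delta:\Omega\to(0,\infty)$, the Cauchy problem \eqref{Cauchy} has a solution $u\in C^\infty(\Omega)$ with
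$$
|u-u_\star|<\delta\quad\text{on }\Omega .
$$
Moreover:
\begin{enumerate}
\item If $u_\star$ is a smooth solution near a closed subset $\Sigma$ of $\Omega$, one can take $u=u_\star$ on $\Sigma$.
\item If $u_\star$ is smooth and $\alpha<1/2$, one can take $u$ arbitrarily close to $u_\star$ in $C^\alpha_{\rm loc}(\Omega)$.
\end{enumerate}
\end{theo}

\begin{coro}\label{coro}
\begin{enumerate}
\item If $\cG(0,x_0,u_0)\ne0$, every smooth datum with $h(x_0)=u_0$ has a smooth solution near $(0,x_0)$.
\item Assume that the system is free everywhere. Then for all $h,h_1\in C^\infty(\R^d)$ and $t_1>0$ there is a solution $u\in C^\infty([0,\infty)\times\R^d)$ of \eqref{Cauchy} with $u(t_1,\cdot)=h_1$.
\end{enumerate}
\end{coro}

\begin{theo}[Local existence and non-uniqueness]\label{th.local}
Let $h$ be smooth near $x_0$, and assume that the system is weakly free at the initial jet. Then \eqref{Cauchy} has a smooth solution $u$ in a neighborhood $\Omega$ of $(0,x_0)$ in $\{t\ge0\}$. For every closed ball in $\Omega\cap\{t>0\}$ there are other solutions, arbitrarily close to $u$ in $C^\infty$, which equal $u$ outside the ball. There are uncountably many germs of smooth solutions at $(0,x_0)$.
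\end{theo}

\begin{remark}
The exponent $1/2$ cannot be increased. For $\alpha>1/2$ the product is continuous on $C^\alpha\times C^{\alpha-1}$, so $\cP$ is continuous from $C^\alpha_{\rm loc}$ to distributions. A smooth $C^\alpha$ limit of solutions is then a solution.
\end{remark}

\begin{remark}
Some restriction on the dimension is needed. For $d=1$ and $N=2$ the elliptic systems form an open set, and Hadamard's non-existence argument applies to the analytic ones (see \cite{Me05}). We do not claim that our bounds on $d$ are optimal. Conservation laws and semilinear systems have $Y_i=0$ and are not covered. The data may be Gevrey or analytic, but we only prove that the solutions are $C^\infty$.
\end{remark}

\section{The model operator}\label{sec.model}

Let $M$ be the compact quotient of $\R^2_p\times\R^2_q\times\R_\theta$ by the maps
$$
(p,q,\theta)\mapsto(p+a,\;q+b,\;\theta+c+a\cdot q),\qquad(a,b,c)\in\Z^5 .
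$$
The divergence-free fields $P_j=\d_{p_j}$, $Q_j=\d_{q_j}+p_j\d_\theta$ and $T=\d_\theta$ descend to $M$. Their only non-zero brackets are $[P_j,Q_j]=T$. With $\sigma=2^{1/4}$ we put
$$
\Lambda'=\begin{pmatrix}P_1+\sigma P_2&-Q_1-\sigma Q_2\\Q_1-\sigma Q_2&P_1-\sigma P_2\end{pmatrix},\qquad D=P_1+\sigma Q_1+\sigma^2P_2+\sigma^3Q_2,
$$
and $\Lambda=\diag(\Lambda',D\,\Id_{N-2})$. Identifying $\R^2$ with $\C$, and writing $Z_j=P_j+iQ_j$, we have
\begin{equation}\label{complex}
\Lambda'w=Z_1w+\sigma\bar Z_2\bar w .
\end{equation}

The classical theta function (see \cite{AT})
$$
\Theta=\Theta_1+i\Theta_2=c_0\,e^{-2\pi i\theta}\sum_{\nu\in\Z^2}e^{-\pi|p-\nu|^2+2\pi i\nu\cdot q}
$$
is defined on $M$, and each of its terms is annihilated by $Z_1$ and $Z_2$. Thus $\Lambda'\Theta=0$. We denote mean values by $\av{\cdot}$. Clearly $\av\Theta=0$ and $\Theta(0)\neq0$. Since $T\Theta_1=2\pi\Theta_2$, we can fix $c_0>0$ so that
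\begin{equation}\label{area}
\av{\Theta_2T\Theta_1}=-\av{\Theta_1T\Theta_2}=1,\qquad\av{\Theta_jT\Theta_j}=0 .
\end{equation}

We shall superpose $J=2N\cdot2^n$ families of waves, so that profiles live on $M^J$. An upper index $k$ refers to the $k$-th factor. Let $s_k=2^{k/(2J+1)}$ for $1\le k\le J$, and
$$
\bP_j=\sum_ks_kP^k_j,\qquad\bQ_j=\sum_ks_kQ^k_j,\qquad\bT=\sum_ks_k^2T^k .
$$
These fields satisfy the same relations as $P_j,Q_j,T$. We define $\bZ_j$, $\bLa'$, $\bD$ and $\bLa$ from them as above. Let $\Pi$ be the average in $\theta^1,\dots,\theta^J$, and let $C^\infty_*$ be the space of smooth functions of mean zero on $M^J$.

\begin{lemma}\label{lem.model}
The operators $\bLa'$ on $(C^\infty_*)^2$, $\bD$ on $\Pi C^\infty_*$, and $\bT$ on $\ker\Pi$ have linear right inverses in these spaces, continuous for the $C^\infty$ topology. If a function does not depend on the $k$-th factor, neither does its image by these inverses.
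\end{lemma}

The proof is postponed to the Appendix.

\section{Highly oscillating solutions}\label{sec.osc}

\subsection{Setting}\label{sec.setting}

We write $\|\cdot\|_j$ for the $C^j$ norm. Fix $y_0\in\{t\ge0\}$ and radii $R<R'$. Let $B\subset B'$ be the intersections with $\{t\ge0\}$ of the corresponding closed balls centered at $y_0$. Fix $\uu\in C^\infty(B')$. Let $g$ range over a bounded subset $\mathcal B$ of $C^\infty(\R^n;\R^N)$, made of functions supported in $B$. In particular $g$ is flat at $t=0$. We look for $v\in C^\infty(\R^n)$, supported in $B'$, such that
\begin{equation}\label{goal}
E(v):=g+\cP(\uu)-\cP(\uu+v)=0 .
\end{equation}

Fix $\g\in(0,1/16]$. We treat two cases together. In both, $\delta_0\in(0,1/2]$ is given.
\begin{itemize}
\item \emph{Free case.} There holds $\cG(y,u)\ge ct^m$ for $y\in B'$ and $|u-\uu(y)|\le\delta_0$. We put $j_0=0$ and $\kappa=4\g$.
\item \emph{Weakly free case.} The system is weakly free at all $1$-jets over $B'$ at distance at most $\delta_0$ from that of $\uu$. We put $j_0=1$ and $\kappa=m=0$.
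\end{itemize}

Let $\mu$ be a large parameter. The wave parameter $\e$ and the cell size $\ell$ are
\begin{equation}\label{param}
\e=\mu^{-b},\quad b=(4m+3)/\g,\qquad\ell=\e^{3/4}.
\end{equation}
Thus $\mu^{4m+3}=\e^{-\g}$ and $\mu\ell\to0$. Let $K_\mu=\{t\ge1/\mu,\ |y-y_0|\le R'-1/\mu\}$. Choose cut-offs $0\le\psi_\mu\le1$, supported in $K_\mu$ and equal to $1$ on $K_{\mu/2}$, with $\|\psi_\mu\|_j\lesssim\mu^j$. Let $S_\mu$ be a smooth Fourier truncation at frequency $\mu$, so that
$$
\|S_\mu v\|_j\lesssim\mu^j\|v\|_0,\qquad\|v-S_\mu v\|_j\lesssim\mu^{j-k}\|v\|_k\quad(j\le k).
$$
Let $\cV_\mu$ be the set of functions $v=\psi_\mu S_\mu\tilde v$ with $\|\tilde v\|_0\le1$ and $\|v\|_{j_0}\le\delta_0$. They satisfy $\|v\|_j\lesssim\mu^j$ for all $j$.

In this section $v\in\cV_\mu$ and $u=\uu+v$. \emph{All constants are independent of $\mu$, $v$ and $g$}, and $\mu$ is large enough. For a function $c(y)$, the notation $c=O(\e^r)$ means that $|(\ell\d_y)^\beta c|\le C_\beta\e^r$ for all $\beta$.

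\begin{prop}[Approximate solutions]\label{prop.key}
Fix $\rho\ge1+\g-\kappa$ and $L>0$, and put $a(\rho)=2\rho+\kappa-2+\g$. If $\|E(v)\|_0\le\e^{a(\rho)}$, there is a smooth $w$ supported in $K_{4\mu}$ such that
$$
\|E(v+w)\|_0\lesssim\e^L,\qquad\|w\|_0\gtrsim\e^\rho,\qquad\|w\|_j\lesssim\e^{\rho-(2+\g)j}\quad\text{for all }j .
$$
\end{prop}

The rest of the section is the proof. We put $\tau=\rho+\kappa-2$, and note that
\begin{equation}\label{ineq}
\tau\ge\g-1,\qquad\rho-2-\g\ge-\tfrac{11}8,\qquad\rho-\tfrac{11}8\ge\tau+\g .
\end{equation}

\subsection{Cells and phases}

Take $\chi\ge0$ in $C^\infty_c((-1,1)^n)$ with $\sum_{\nu\in\Z^n}\chi(\cdot-\nu)^2=1$. We label by $k=1,\dots,J$ the pairs made of a class in $\Z^n/2\Z^n$ and of a vector $e_k$, equal to plus or minus a vector of the canonical basis of $\R^N$. The \emph{cells of type $k$} are the disjoint cubes $\ell(\nu+(-1,1)^n)$, with $\nu$ in the class of $k$. Let $\chi_k(y)$ be the sum of $\chi(y/\ell-\nu)$ over these $\nu$. Then
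\begin{equation}\label{partition}
\sum_k\chi_k^2\,e_k=0,\qquad\sum_k\chi_k^2\,e_k\otimes e_k=2\,\Id .
\end{equation}
A cell is \emph{active} if it meets $K_{4\mu}$. It is then contained in $K_{8\mu}$.

\begin{lemma}[Phases]\label{lem.phases}
Consider an active cell of type $k$, with center $y_c$. There are linear maps $p,q$ with values in $\R^2$ and a polynomial $\phi$ of degree at most two, all in the variable $y-y_c$, vanishing at $y_c$ and with coefficients $\lesssim\mu^{4m+1}$, such that the following holds. Put $\vartheta=d\phi-p\cdot dq$ and $\xi=\vartheta(y_c)$. Then at $y_c$:
\begin{enumerate}
\item[\rm(a)] $dp(X^u_{ij})\cdot P+dq(X^u_{ij})\cdot Q=\Lambda_{ij}$;
\item[\rm(b)] $(\xi(X^u_{ij}))_{ij}=\diag(0,0,\Id_{N-2})$, and the functions $\vartheta(X^u_I)$, $I\in\cI$, have zero differential;
\item[\rm(c)] $(\xi(Y_i))_i=\e^\kappa e_k$, and $|\xi(\d_{u_l}X_{ij})|\lesssim\e^\kappa$.
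\end{enumerate}
\end{lemma}

\begin{proof}
We use the family \eqref{family} in the free case and \eqref{weak} in the weakly free case. At $y_c$ its vectors are bounded, and their exterior product has norm $\gtrsim\mu^{-m}$. So any bounded values on these vectors are taken by a covector of norm $\lesssim\mu^m$. This gives $p$ and $q$.

Define the constants $\omega_{II'}$ by $[\Lambda_I,\Lambda_{I'}]=\omega_{II'}T$. We choose $\xi$, of norm $\lesssim\mu^m$, so as to satisfy the first part of (b), (c), and
\begin{equation}\label{bracket}
\xi([X^u_I,X^u_{I'}])=\omega_{II'} .
\end{equation}
In the weakly free case this is immediate. In the free case we prescribe $\xi(\d_{u_2}X_{i1})=\e^\kappa(e_k)_i$, and zero on the other $\d_{u_l}X_{ij}$. By \eqref{total}, condition \eqref{bracket} then prescribes the values $\xi([X_I,X_{I'}])$. They are bounded, since $\mu\e^\kappa\le1$.

Let $\beta_I$ be the differential at $y_c$ of the function $\xi(X^u_I)-p\cdot dq(X^u_I)$. Its norm is $\lesssim\mu^{2m+1}$. By (a) and \eqref{bracket},
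$$
\beta_{I'}(X^u_I)-\beta_I(X^u_{I'})=\xi([X^u_I,X^u_{I'}])-\omega_{II'}=0 .
$$
Let $\pi^I$ be covectors of norm $\lesssim\mu^m$ dual to the four vectors $X^u_I(y_c)$. The bilinear form
$$
H=\sum_{I,I'}\beta_I(X^u_{I'})\,\pi^I\otimes\pi^{I'}-\sum_I(\pi^I\otimes\beta_I+\beta_I\otimes\pi^I)
$$
is symmetric, has norm $\lesssim\mu^{4m+1}$, and satisfies $H(X^u_I(y_c),\cdot)=-\beta_I$. We take $\phi=\xi(y-y_c)+\frac12H(y-y_c,y-y_c)$.
\end{proof}

Let $X$ be a vector field with $\|X\|_j\lesssim\mu^j$, and let $c$ be one of $dp(X)$, $dq(X)$, $\vartheta(X)$. The derivatives of order $j$ of $c$ are $\lesssim\mu^{4m+1+j}$. By Taylor's formula and \eqref{param}, on the cell,
\begin{equation}\label{taylor}
c=O(\e^{-\g}),\qquad c-c(y_c)=O(\e^{-\g}\ell),\qquad c-c(y_c)=O(\e^{-\g}\ell^2)\ \text{ if }dc(y_c)=0 .
\end{equation}
We denote by $p^k,q^k,\phi^k,\vartheta^k,\xi^k$ the objects defined in this way on the active cells of type $k$, and by zero elsewhere. Finally $\Psi=(\Psi^1,\dots,\Psi^J):\R^n\to M^J$ is given by
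$$
\Psi^k=\big(s_kp^k/\e,\ s_kq^k/\e,\ s_k^2\phi^k/\e^2\big).
$$

\subsection{Functional spaces}

Let $\eta=\exp(1-1/\psi_{4\mu})$, extended by zero. This smooth function is supported in $K_{4\mu}$ and equals $1$ on $K_{2\mu}$. Where $\eta>0$,
\begin{equation}\label{eta}
|(\ell\d_y)^\beta\eta^{\pm1}|\lesssim\eta^{\pm1}(1+|\log\eta|)^{2|\beta|}.
\end{equation}

\begin{defi}[Profiles]
A \emph{profile} is a smooth function $W$ on $\R^n\times M^J$, depending on $(\mu,v,g)$, such that $W(y,\cdot)$ is independent of the $k$-th factor whenever $y\notin\supp\chi_k$. For $i\in\{1,2\}$ it belongs to $\EE^r_i$ if, for all $\beta$, $j$ and $0<i'<i$,
$$
\|(\ell\d_y)^\beta W(y,\cdot)\|_{C^j(M^J)}\le C_{\beta,j,i'}\,\e^r\eta(y)^{i'} .
$$
\end{defi}

We have $\EE^r_1\cdot\EE^{r'}_1\subset\EE^{r+r'}_2\subset\EE^{r+r'}_1$. By \eqref{eta}, $\eta\in\EE^0_1$ and $\eta^{-1}\EE^r_2\subset\EE^r_1$; the quotient extends smoothly by zero because all its derivatives are dominated by $\eta^{1/2}$. The mean $\av\cdot$ over $M^J$, the projector $\Pi$ and the inverses of Lemma \ref{lem.model} act at fixed $y$, and preserve these spaces.

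To a profile we associate the function $w(y)=W(y,\Psi(y))$. It is smooth, since $\Psi^k$ is smooth near $\supp\chi_k$ and plays no role elsewhere. For a vector field $X$ on $\R^n$, the chain rule and $\d_{q_j}=Q_j-p_jT$ give $Xw=(\widehat XW)(y,\Psi(y))$, where
\begin{equation}\label{hat}
\widehat X=X+\e^{-1}\sum_ks_k\big(dp^k(X)\cdot P^k+dq^k(X)\cdot Q^k\big)+\e^{-2}\sum_ks_k^2\,\vartheta^k(X)\,T^k .
\end{equation}
The terms of index $k$ in $\widehat XW$ vanish off $\supp\chi_k$, so $\widehat XW$ is again a profile. By \eqref{taylor}, $\widehat\d_{y_j}$ maps $\EE^r_1$ to $\EE^{r-2-\g}_1$. Hence
\begin{equation}\label{wbound}
W\in\EE^r_1\quad\Longrightarrow\quad\|w\|_j\lesssim\e^{r-(2+\g)j}.
\end{equation}

Replacing $\d_y$ by $\widehat\d_y$ in $\cP(u+W)-\cP(u)$, we get a profile $\Phi(W)$ whose associated function is $\cP(u+w)-\cP(u)$. We split it as
$$
\Phi(W)=\bL W+\bB(W,W)+\bR(W).
$$
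The linear part is $\bL=(\widehat{X^u_{ij}})_{ij}+C(y)$, with $C=O(\e^{-\g})$. The main quadratic part is
$$
\bB(V,W)_i=\e^{-2}\sum_{k,j,l}s_k^2\,\xi^k(\d_{u_l}X_{ij})\,V_l\,T^kW_j,
$$
where the coefficient $\xi^k(\d_{u_l}X_{ij})$ is frozen at the center of each cell.

\subsection{The linear part}

The fields on $M^J$ are divergence-free, and the coefficients of $\bL$ depend on $y$ only. Hence
\begin{equation}\label{meanzero}
\av W=0\quad\Longrightarrow\quad\av{\bL W}=0 .
\end{equation}
For a family $c=(c_k(y))_k$ of scalar amplitudes, we put
$$
\Theta[c]=\sum_ks_k^{-1}c_k\chi_k\,(\Theta^k_1,\Theta^k_2,0,\dots,0).
$$

\begin{lemma}\label{lem.linear}
\begin{enumerate}
\item If $F\in\EE^{r-1}_1$ has mean zero, there is $V\in\EE^r_1$ of mean zero with $\bL V-F\in\EE^{r-3/4}_1$.
\item If $c_k\in\EE^r_1$ for all $k$, there is $V\in\Theta[c]+\EE^{r+5/8}_1$ of mean zero with $\bL V\in\EE^{r-3/4}_1$.
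\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{hat}, \eqref{taylor} and Lemma \ref{lem.phases}(a),(b),
$$
\bL=\e^{-1}\bLa+\e^{-2}\diag(0,0,\Id)\,\bT+\bN+\bL_1,\qquad\bN=\sum_kN_k(y)T^k .
$$
Here $N_k$ collects the variations over the cell of $\e^{-2}s_k^2\vartheta^k(X^u_{ij})$ for $ij\notin\cI$. It is $O(\e^{-11/8})$, and its upper left $2\times2$ block is zero. The operator $\bL_1$ collects the derivatives in $y$, which cost $\ell^{-1}$, and terms whose coefficients are $O(\e^{-\g})$, $O(\e^{-1-\g}\ell)$ or $O(\e^{-2-\g}\ell^2)$. It maps $\EE^r_1$ to $\EE^{r-3/4}_1$.

Split vectors as $F=(F',F'')\in\R^2\times\R^{N-2}$. In the first case, Lemma \ref{lem.model} gives $V'\in\EE^r_1$ of mean zero with $\bLa'V'=\e F'$. In the second case the same equation holds with $F=0$ and $(V',0)=\Theta[c]$. In both cases put $V=(V',V''_1+V''_2)$, with
$$
V''_1=\e\,\bD^{-1}\Pi F''\in\EE^r_1,\qquad V''_2=\e^2\,\bT^{-1}\big((1-\Pi)F''-(\bN(V',0))''\big)\in\EE^{r+5/8}_1 .
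$$
This makes sense because $\Pi\bN=0$. Since $T^kV''_1=0$ and $(\bN(V',0))'=0$, we find
$$
\bL V-F=\bN(0,V''_2)+\e^{-1}(0,\bD V''_2)+\bL_1V\in\EE^{r-3/4}_1 .\qedhere
$$
\end{proof}

\subsection{The nonlinear terms}

\begin{lemma}\label{lem.nonlinear}
The map $\bB$ sends $\EE^r_1\times\EE^{r'}_1$ to $\EE^{r+r'+\kappa-2}_2$. For amplitudes $c_k\in\EE^r_1$ and $c'_k\in\EE^{r'}_1$,
\begin{equation}\label{mean}
\av{\bB(\Theta[c],\Theta[c'])}=\e^{\kappa-2}\sum_kc_kc'_k\,\chi_k^2\,e_k .
\end{equation}
If $W\in\EE^\rho_1$ and $V\in\EE^r_1$ with $r\ge\rho$, then $\bR(W+V)-\bR(W)\in\EE^{r+\tau+\g}_2$.
\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{lem.phases}(c). In \eqref{mean}, products of functions on two different factors have mean zero. By \eqref{area}, the $k$-th factor contributes $\e^{-2}c_kc'_k\chi_k^2\,\xi^k(Y_i)$ to the $i$-th component, and we use (c) again.

By Taylor's formula in $W$ and \eqref{taylor}, $\bR(W)$ is a finite sum of terms of the forms
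$$
c(y)\,W_l\,\d W_j,\qquad G(y,W)\,W_lW_{l'}\,\widehat\d_{y_i}(u_j+W_j),\qquad G(y,W)\,W_lW_{l'} .
$$
Here $c=O(\e^{-11/8})$ on each cell, $\d$ is a component of $\ell\d_y$, $P^k$, $Q^k$ or $T^k$, and $G$ is bounded, for bounded $W$, together with all its derivatives in $\ell\d_y$ and $\d_W$. Since $\rho-2-\g\ge-11/8$, the increment of each term lies in $\EE^{r+\rho-11/8}_2$. We conclude with the last inequality of \eqref{ineq}.
\end{proof}

\subsection{Proof of Proposition \ref{prop.key}}

\emph{The source.} Let $\tilde E=\psi_{2\mu}E(v)$. As $v$ is supported in $K_\mu$, we have $E(v)-\tilde E=(1-\psi_{2\mu})g$. This function is supported in $\{t\le1/\mu\}$. Since $g$ is flat at $t=0$, it is smaller than any power of $\e$. Next, $\|\tilde E\|_0\le\e^{a(\rho)}$ and $\|\tilde E\|_k\lesssim\mu^{k+1}$ for all $k$. By interpolation, with $k$ large,
$$
\|\tilde E\|_j\lesssim\e^{a(\rho)}\big(\e^{-a(\rho)/k}\mu^{1+1/k}\big)^j\lesssim\e^{a(\rho)}\ell^{-j}.
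$$
As $\eta=1$ on the support of $\tilde E$, this means that $\tilde E\in\EE^{\rho+\tau+\g}_2$.

\emph{The induction.} Let $W^0=\Theta[c^0]$, with $c^0_k=\e^\rho\eta$ for all $k$. For $r=\rho+\g,\rho+2\g,\dots$ we construct a profile $W$ such that, with $F=\Phi(W)-\tilde E$,
\begin{equation}\label{induction}
\av W=0,\qquad W-W^0\in\EE^{\rho+\g}_1,\qquad F-\av F\in\EE^{r-1}_1,\qquad\av F\in\EE^{r+\tau}_2 .
\end{equation}
We shall use several times that $\EE^{r+\tau}_2\subset\EE^{r+\g-1}_1$, by \eqref{ineq}.

For $r=\rho+\g$, let $W$ be given by Lemma \ref{lem.linear}(2) applied to $c^0$. By Lemma \ref{lem.nonlinear},
$$
F\in\bL W+\bB(W^0,W^0)+\EE^{\rho+\tau+\g}_2 .
$$
The first two terms lie in $\EE^{\rho+\g-1}_1$. They have mean zero by \eqref{meanzero}, \eqref{mean} and \eqref{partition}. This gives \eqref{induction}.

Assume \eqref{induction} at order $r$. We first correct the oscillating part. Lemma \ref{lem.linear}(1) gives $V_1\in\EE^r_1$, of mean zero, with $\bL V_1+F-\av F\in\EE^{r-3/4}_1$. Let $F_1=\Phi(W+V_1)-\tilde E$. By Lemma \ref{lem.nonlinear} the nonlinear terms change by an element of $\EE^{r+\tau}_2$. With \eqref{meanzero}, this gives
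$$
F_1-\av{F_1}\in\EE^{r+\g-1}_1,\qquad\av{F_1}\in\EE^{r+\tau}_2 .
$$

We then correct the mean. Put
$$
c_k=-\tfrac14\,\e^{-\tau}\eta^{-1}\,e_k\cdot\av{F_1}\in\EE^r_1 .
$$
Let $V_2$ be given by Lemma \ref{lem.linear}(2), and let $F_2=\Phi(W+V_1+V_2)-\tilde E$. Since $r\ge\rho+\g$, Lemma \ref{lem.nonlinear} gives
$$
F_2\in F_1+\bL V_2+\big(\bB(W^0,\Theta[c])+\bB(\Theta[c],W^0)\big)+\EE^{r+\tau+\g}_2 .
$$
The term $\bL V_2$ lies in $\EE^{r-3/4}_1$ and has mean zero. The term in parentheses lies in $\EE^{r+\tau}_2$. By \eqref{mean} and \eqref{partition}, its mean is
$$
2\e^\tau\eta\sum_kc_k\chi_k^2e_k=-\av{F_1}.
$$
So $W+V_1+V_2$ satisfies \eqref{induction} at order $r+\g$.

\emph{Conclusion.} We stop when $r\ge L+1$, and let $w$ be the function associated with $W$. Then
$$
E(v+w)=E(v)-\tilde E-F(\cdot,\Psi)
$$
is $\lesssim\e^L$, and the upper bounds on $w$ follow from \eqref{wbound}. For the lower bound, take $y\in\ell\Z^n\cap K_\mu$. If $y$ is the center of a cell of type $k$, then $\chi_k(y)=1$ and $\Psi^k(y)=0$. Otherwise $\chi_k(y)=0$. Thus $w(y)$ equals $\e^\rho(\sum s_k^{-1})(\Theta(0),0)$, with a sum over $2N$ values of $k$, up to an error $\lesssim\e^{\rho+\g}$. \qed

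\section{Existence of solutions}\label{sec.existence}

\subsection{The iteration}

We keep the setting of Section \ref{sec.setting}. Put $\mu'=\e^{-4}$, and let $\e'=\e^{4b}$ be the wave parameter associated with $\mu'$.

\begin{lemma}\label{lem.step}
For each $\rho\ge1+\g-\kappa$ there is $\mu_*(\rho)$ with the following property. Let $\mu\ge\mu_*(\rho)$, $g\in\mathcal B$ and $v\in\cV_\mu$, with $\|E(v)\|_0\le\e^{a(\rho)}$. Then there is $v'=\psi_{\mu'}S_{\mu'}\tilde v$, with $\|\tilde v\|_0\le1$, such that
$$
\|E(v')\|_0\le(\e')^{a(\rho+1)},\qquad\|v'-v\|_0\ge\e^{\rho+\g},
$$
and $\|v'-v\|_j\le\e^{\rho-\g-(2+\g)j}$ for $0\le j\le\rho+1$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop.key} with $L>4b\,a(\rho+1)$, and take $\tilde v=v+w$. Then $\|\tilde v\|_0\le1$ and $\|\tilde v\|_k\lesssim\e^{-3k}$, and $\psi_{\mu'}=1$ on the support of $\tilde v$. Hence, for all $k\ge j$,
$$
\|v'-\tilde v\|_j\lesssim(\mu')^{j-k}\e^{-3k}=\e^{k-4j}.
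$$
So $v'-\tilde v$ and $E(v')-E(\tilde v)$ are smaller than any power of $\e$. Each of the finitely many claims then follows from Proposition \ref{prop.key} with a positive power of $\e$ to spare, which absorbs the constants.
\end{proof}

\begin{prop}[Exact solutions]\label{prop.exact}
Let $\delta_1>0$.
\begin{enumerate}
\item In the free case, for all $g\in\mathcal B$ and $0<\alpha<1/2$, equation \eqref{goal} has a solution $v\in C^\infty(\R^n)$, supported in $B'$, with $\|v\|_{C^\alpha}<\delta_1$.
\item In the weakly free case, for every $j$ there is $c>0$ with the following property. If $g\in\mathcal B$ and $\|g\|_0\le c$, equation \eqref{goal} has a solution $v\in C^\infty(\R^n)$, supported in $B'$, with $0<\|v\|_j<\delta_1$.
\end{enumerate}
\end{prop}

\begin{proof}
We start from $v_0=0$, for which $E(v_0)=g$, and from a large $\mu_0\ge\mu_*(\rho_0)$. In the free case we choose $\g$ with $5\g<1-2\alpha$, and $\rho_0=1-3\g$. Then $a(\rho_0)=-\g$, so $\|g\|_0\le\e_0^{a(\rho_0)}$ for large $\mu_0$. In the weakly free case we choose $\rho_0=3j+4$, and we let $c=\e_0^{a(\rho_0)}$ once $\mu_0$ is fixed.

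Given $(v_i,\mu_i,\rho_i)$, we let $v_{i+1}=v_i'$ and $\mu_{i+1}=\mu_i'$ be given by Lemma \ref{lem.step}. We put
$$
\rho_{i+1}=\rho_i+1\quad\text{if }\mu_{i+1}\ge\mu_*(\rho_i+1),\qquad\rho_{i+1}=\rho_i\quad\text{otherwise}.
$$
In both cases $\|v_{i+1}-v_i\|_{j_0}\le\e_i^{1/2}$, and $\sum_i\e_i^{1/2}\le\delta_0$ for large $\mu_0$. So $v_{i+1}\in\cV_{\mu_{i+1}}$. As $a$ is increasing, the lemma applies again.

Since $\mu_i\to\infty$, the sequence $\rho_i$ cannot be stationary, so $\rho_i\to\infty$. For each $k$ we then have $\|v_{i+1}-v_i\|_k\le\e_i$ for large $i$. Thus $v_i$ converges in $C^\infty(\R^n)$ to a function $v$ supported in $B'$, and $E(v)=0$.

In the free case, interpolation between $C^0$ and $C^1$ gives
$$
\|v\|_{C^\alpha}\lesssim\sum_i\e_i^{1-4\g-(2+\g)\alpha},
$$
and the exponent is positive. In the weakly free case, $\|v\|_j\le\sum_i\e_i$ and $\|v\|_0\ge\e_0^{\rho_0+\g}-2\e_1^{\rho_0-\g}>0$. It remains to take $\mu_0$ large.
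\end{proof}

\subsection{Conclusion: proof of the results}

The equation and the datum determine all the functions $\d_t^ju(0,\cdot)$. By Borel's lemma there is a smooth function $\tilde u$ with these derivatives. It has trace $h$, and $\cP(\tilde u)$ is flat at $t=0$.

\begin{proof}[Proof of Theorem \ref{th.global}]
Decreasing $\delta$, we may assume that the $\delta$-neighborhood of the graph of $u_\star$ is contained in $\cU$. We allow $\Sigma$ to be empty. Cover $\Omega$ by three open sets:
\begin{itemize}
\item a neighborhood of $\Sigma$ in which $u_\star$ is a smooth solution;
\item a neighborhood of $\{t=0\}\setminus\Sigma$ in $\Omega\setminus\Sigma$ in which $|\tilde u-u_\star|<\delta/2$;
\item the set $(\Omega\setminus\Sigma)\cap\{t>0\}$.
\end{itemize}
With a partition of unity we glue $u_\star$, $\tilde u$ and a smooth $\delta/2$-approximation of $u_\star$. The result $u^0$ is smooth, equals $u_\star$ near $\Sigma$, and satisfies $|u^0-u_\star|<\delta/2$. It has the Taylor series of $\tilde u$ at $t=0$, because $u_\star$ has it wherever it is a smooth solution.

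If $u_\star$ is smooth, we replace $u^0$ by $u_\star+\zeta(t/t_0)(u^0-u_\star)$, where $0\le\zeta\le1$ is a cut-off equal to $1$ near $0$. This keeps the properties above. As $u^0-u_\star$ vanishes at $t=0$, the new function tends to $u_\star$ in $C^\alpha_{\rm loc}$ when $t_0\to0$.

The support of $\cP(u^0)$ is closed in $\Omega$ and does not meet $\Sigma$. So we can write $-\cP(u^0)=\sum_{i\ge1}g_i$, with $g_i$ smooth, flat at $t=0$ and supported in $B_i$. Here the pairs $B_i\subset B'_i\subset\Omega\setminus\Sigma$ are as in Section \ref{sec.setting}, and the family $(B'_i)$ is locally finite in $\Omega$.

We define $u^i=u^{i-1}+v^i$ by induction, applying Proposition \ref{prop.exact}(1) with $\uu=u^{i-1}$, $g=g_i$ and $\delta_1\le2^{-i-1}\min_{B'_i}\delta$. This is possible because $|u^{i-1}-u_\star|<\delta$, so that the graph of $u^{i-1}$ over $B'_i$ is a compact subset of $\cU$. We get $\cP(u^i)=\cP(u^{i-1})+g_i$. The sequence $u^i$ is locally stationary. Its limit $u$ is a smooth solution with trace $h$, equal to $u_\star$ on $\Sigma$, and $|u-u_\star|<\delta$. Finally $\sum_i\|v^i\|_{C^\alpha}$ can be made as small as we wish.
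\end{proof}

\begin{proof}[Proof of Corollary \ref{coro}]
For the first point take $u_\star(t,x)=h(x)$ and $\Omega$ small. For the second, note that $\cG>0$ for $t>0$, and that this condition is invariant under translation and reversal of time. So Theorem \ref{th.global} gives solutions with datum $h_1$ on $\{t\ge t_1\}$ and on $\{0<t\le t_1\}$. They have the same Taylor series at $t=t_1$, hence form one smooth solution. Choose a continuous $u_\star$ with trace $h$ which equals this solution near $\Sigma=\{t=t_1\}$, and apply the theorem once more.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.local}]
Take $\uu=\tilde u$ and $y_0=(0,x_0)$. By continuity, we are in the weakly free case if $R'$ and $\delta_0$ are small. Let $\zeta$ be as above, supported in $[-1,1]$. For $0<t_0\le1$ put
$$
g_{t_0}=-\zeta(t/t_0)\,\zeta(|y-y_0|/R)\,\cP(\tilde u)\quad\text{for }t\ge0,\qquad g_{t_0}=0\quad\text{for }t<0 .
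$$
By flatness, this family is bounded in $C^\infty$ and tends to $0$ with $t_0$. For small $t_0$, Proposition \ref{prop.exact}(2) gives $u=\tilde u+v$ with $\cP(u)=\cP(\tilde u)+g_{t_0}$. This is a solution of \eqref{Cauchy} in a neighborhood $\Omega$ of $y_0$. As $\|v\|_1\le\delta_0$, the system is weakly free along $u$.

In any closed ball of $\Omega\cap\{t>0\}$ we can now apply Proposition \ref{prop.exact}(2) with $\uu=u$ and $g=0$. This gives the non-zero perturbations supported in the ball. Take disjoint closed balls converging to $y_0$, and such perturbations $v^i$ with $\|v^i\|_i\le2^{-i}$. For every set $S$ of integers, $u+\sum_{i\in S}v^i$ is a smooth solution. Two sets whose symmetric difference is infinite give different germs.
\end{proof}

\section{Appendix: on the model operator}

We prove Lemma \ref{lem.model}. Since $\bZ_1$ and $\bar\bZ_2$ commute, \eqref{complex} gives
$$
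\bLa'\big(\bar\bZ_1F-\sigma\bar\bZ_2\bar F\big)=\Box F,\qquad\Box:=\bZ_1\bar\bZ_1-\sqrt2\,\bar\bZ_2\bZ_2 .
$$
It is enough to show that $\Box$ on $C^\infty_*$, $\bD$ on $\Pi C^\infty_*$ and $\bT$ on $\ker\Pi$ are bijective, with continuous inverses. Indeed the average over the $k$-th factor commutes with these operators, hence with their inverses, and this gives the last claim of the lemma. The role of Diophantine conditions for operators like $\Box$ on the Heisenberg group was found by M\"uller and Ricci; see the survey \cite{Mu}.

\subsection{Small divisors}

The field $\Q(s_1)$ has odd degree $2J+1$. Hence the $s_k$ are linearly independent over $\Q$, so are the $s_k^2$, and $1,\sigma,\sigma^2,\sigma^3$ are linearly independent over $\Q(s_1)$. We also use Liouville's remark: the product of the conjugates of a non-zero algebraic integer has modulus at least $1$. So a non-zero integer of $\Q(s_1,\sigma)$ whose conjugates are bounded by a power of $|\nu|$ is bounded below by a negative power of $|\nu|$.

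The range of $\Pi$ consists of functions on the torus $\R^{4J}/\Z^{4J}$. On the Fourier mode $\nu=(\nu_k)\in(\Z^4)^J\setminus\{0\}$, the fields $(\bP_1,\bQ_1,\bP_2,\bQ_2)$ act as $2\pi iz$, where $z=\sum_ks_k\nu_k\ne0$. Up to constant factors, $\bD$ and $\Box$ act as
$$
z_1+\sigma z_2+\sigma^2z_3+\sigma^3z_4\qquad\text{and}\qquad z_1^2+z_2^2-\sqrt2\,(z_3^2+z_4^2).
$$
These numbers are non-zero, hence $\gtrsim|\nu|^{-C}$ in modulus. This settles $\bD$ and $\Box$ on $\Pi C^\infty_*$.

For $\nu\in\Z^J\setminus\{0\}$, let $\mathcal H_\nu$ be the space of smooth functions with $T^kF=2\pi i\nu_kF$ for all $k$. A function of $\ker\Pi$ is the sum of its components in the $\mathcal H_\nu$, and these decay faster than any power of $|\nu|$ in every Sobolev norm. On $\mathcal H_\nu$,
$$
\bT=i\lambda,\qquad\lambda=2\pi\sum_ks_k^2\nu_k,\qquad|\lambda|\gtrsim|\nu|^{-C}.
$$
This settles $\bT$. It remains to invert $\Box$ on $\mathcal H_\nu$, with bounds polynomial in $\nu$.

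\subsection{Reduction to harmonic oscillators}

Let $H_j=-\bP_j^2-\bQ_j^2$. On $\mathcal H_\nu$ we have $-\bZ_j\bar\bZ_j=H_j-\lambda$ and $-\bar\bZ_j\bZ_j=H_j+\lambda$. The real fields
$$
\tilde P^k_j=P^k_j-\frac{2\pi s_k\nu_k}\lambda\,\bP_j,\qquad\tilde Q^k_j=Q^k_j-\frac{2\pi s_k\nu_k}\lambda\,\bQ_j
$$
commute on $\mathcal H_\nu$ with $\bP_1,\bQ_1,\bP_2,\bQ_2$. The operator
$$
\Delta_\nu=1+H_1+H_2-\sum_{j,k}\big((\tilde P^k_j)^2+(\tilde Q^k_j)^2\big)-\sum_k(T^k)^2
$$
is elliptic and self-adjoint on $M^J$. It commutes with the $T^k$, and on $\mathcal H_\nu$ with $H_1$ and $H_2$. Its eigenspaces have finite dimension, so $\mathcal H_\nu$ contains a complete orthonormal family of joint eigenfunctions of $\Delta_\nu$, $H_1$ and $H_2$.

The usual argument with the ladder operators $\bZ_j$ and $\bar\bZ_j$ shows that the eigenvalue of $H_j$ is $|\lambda|(2l_j+1)$, with an integer $l_j\ge0$. The eigenvalue of $\Delta_\nu$ is then at least $2|\lambda|(1+l_1+l_2)$. That of $-\Box$ is
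$$
2|\lambda|\big(l_1-\sqrt2\,(l_2+1)\big)\quad\text{if }\lambda>0,\qquad2|\lambda|\big(l_1+1-\sqrt2\,l_2\big)\quad\text{if }\lambda<0 .
$$
In both cases it is non-zero, with modulus $\gtrsim|\lambda|/(1+l_1+l_2)$. Therefore, for all integers $r\ge0$,
$$
\|\Delta_\nu^r\,\Box^{-1}F\|_{L^2}\lesssim\lambda^{-2}\,\|\Delta_\nu^{r+1}F\|_{L^2},\qquad F\in\mathcal H_\nu .
$$
The coefficients of $\Delta_\nu$ and the inverse of its ellipticity constant are bounded by a power of $|\nu|$. Elliptic regularity gives
$$
\|\Box^{-1}F\|_{H^{2r}}\le C_r|\nu|^{C_r}\|F\|_{H^{2r+2}},\qquad F\in\mathcal H_\nu .
$$
Summing over $\nu$ ends the proof. \qed

\end{document}
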